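\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\Ro}{\mathring{R}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Einstein metrics on isoparametric families]{\textbf{Einstein metrics on isoparametric families in spheres}}
\author{Claude}
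\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Apart from finitely many isoparametric families, every closed isoparametric hypersurface in a unit sphere with finite fundamental group admits an Einstein metric of positive scalar curvature, and so does every focal submanifold $M_+$ of OT-FKM type. The proof has two parts. The first solves the Einstein equation to all orders in the inverse of the dimension. The second passes to an exact solution by elliptic estimates whose constants grow polynomially with the dimension. No reduction to ordinary differential equations or to special holonomy is involved. The examples include simply connected Einstein $n$-manifolds with holonomy $SO(n)$ whose isometry groups have dimension at most $3(\log_2 n)^2$.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

A closed connected hypersurface $M$ of a unit sphere is \emph{isoparametric} if its principal curvatures are constant. Its parallel hypersurfaces and its two focal submanifolds $M_\pm$ form an \emph{isoparametric family}. M\"unzner \cite{Mun} proved that the number $g$ of distinct principal curvatures is $1,2,3,4$ or $6$, and the families have since been classified. For $g=1$ and $g=2$ the hypersurfaces are spheres and products of two spheres. There are four families with $g=3$, found by Cartan, and two with $g=6$ (\cite{DN85}, \cite{Miy13}). With two exceptions, the families with $g=4$ are of OT-FKM type (\cite{CCJ07}, \cite{Chi20}).

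We recall the latter from Ferus, Karcher and M\"unzner \cite{FKM81}. A \emph{symmetric Clifford system} on $\R^{2l}$ consists of symmetric matrices $P_0,\ldots,P_m$, $m\geq1$, with $P_\alpha P_\beta+P_\beta P_\alpha=2\delta_{\alpha\beta}I$. It exists exactly when $l=k\delta(m)$ for a positive integer $k$, where
$$\delta(1),\ldots,\delta(8)=1,2,4,4,8,8,8,8,\qquad \delta(m+8)=16\,\delta(m).$$
If $l-m-1>0$, then
$$M_+=\{x\in S^{2l-1}(1)~|~\langle P_0x,x\rangle=\cdots=\langle P_mx,x\rangle=0\}$$
is a focal submanifold of an isoparametric family with multiplicities $(m,l-m-1)$. It is an $S^{l-m-1}$-bundle over $S^{l-1}$, and the hypersurfaces of the family are diffeomorphic to $M_+\times S^m$. The system is \emph{indefinite} if $m\equiv0 \pmod 4$ and $P_0\cdots P_m\neq\pm I$. For each $l$ there are finitely many systems up to equivalence. We denote by $G\subset O(2l)$ the compact group generated by the centralizer $Z$ of the system and by the matrices $\sum c_\alpha P_\alpha$ with $\sum c_\alpha^2=1$. It preserves $M_+$, and $\dim G=\dim Z+m(m+1)/2$.

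Qian, Tang and Yan \cite{QTY21} studied the topology of these families and the curvature of their induced metrics. They showed that $M_+$ is not homotopy equivalent to $S^{l-1}\times S^{l-m-1}$ when $l>8$, and that the minimal hypersurface has positive Ricci curvature when both multiplicities are at least $2$. The Einstein condition fails almost always for the induced metric. By \cite{QTY13}, only two focal submanifolds with $g=4$ satisfy it, and Tang and Yan \cite{TY15} went on to study weaker conditions. This leaves the question whether the manifolds of an isoparametric family carry Einstein metrics at all.

For $m=1,2$, and for $m=4$ in the definite case, $M_+$ is a real, complex or quaternionic Stiefel manifold, and homogeneous Einstein metrics are classical (see \cite{Je73}). In general the usual methods do not reach $M_+$. They rely on K\"ahler or Sasakian geometry (\cite{BGK05}), on a bundle structure over an Einstein base (\cite{WZ90}), or on a group action of small cohomogeneity (\cite{Bo98}, and recently \cite{Ch24}, \cite{NW25}, \cite{CR26}). When $k=1$, however, the dimension of $M_+$ grows exponentially in $m$, while that of $G$ grows quadratically.

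We answer the question for $M_+$ and for $M$, up to finitely many exceptions. Let $g_0$ be the induced metric of $M_+$, and put
$$\theta_{\alpha\beta}=\langle P_\alpha P_\beta x,\,\cdot\,\rangle\quad(\alpha\neq\beta),\qquad \Theta=\sum_{\alpha<\beta}\theta_{\alpha\beta}\otimes\theta_{\alpha\beta}.$$

\vspace{2mm}
\noindent\textbf{Theorem 3.1.}
\emph{There are absolute constants $l_0$ and $C$ such that every focal submanifold $M_+$ of OT-FKM type with $l\geq l_0$ carries a $G$-invariant metric $g_E$ with}
$$\Ric(g_E)=2(l-m-2)\,g_E,\qquad \Big|g_E-g_0+\frac{\Theta}{l-m-2}\Big|_{\op}\leq\frac{(\log l)^C}{l^2}.$$

\vspace{1mm}
The bound $l_0$ does not depend on $m$, and all indefinite systems are included. The definite case with $m=8$ gives Einstein metrics on the octonionic Stiefel manifolds $V_2(\mathbb{O}^k)$ for large $k$. Together with the classification, Theorem 3.1 yields

\vspace{2mm}
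\noindent\textbf{Theorem 3.2.}
\emph{Apart from finitely many isoparametric families, a closed isoparametric hypersurface in a unit sphere admits an Einstein metric of positive scalar curvature if and only if its fundamental group is finite.}
\vspace{2mm}

We also show that the new metrics can be very far from homogeneous.

\vspace{2mm}
\noindent\textbf{Theorem 3.3.}
\emph{For $l$ sufficiently large, with $n=\dim M_+$, the following hold.}
\begin{itemize}
\item[(i).] \emph{If the Clifford system is not indefinite, then $\dim\Isom(M_+,g_E)=\dim G$.}
\item[(ii).] \emph{If $k=1$, then $(M_+,g_E)$ is simply connected, has holonomy $SO(n)$, and satisfies $\dim\Isom(M_+,g_E)\leq 3(\log_2n)^2$.}
\end{itemize}

\begin{rem}
We do not compute $l_0$, and we do not treat $M_-$. In many cases $M_-$ is a product of two spheres by Theorem 2.1 of \cite{QTY21}, but our method does not apply to the non-trivial sphere bundles that occur otherwise.
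\end{rem}

The proof starts from the formula $\Ric(g_0)=2(l-m-2)g_0+2\Theta$, which says that $g_0$ is almost Einstein when the dimension is large. To leading order, the linearized equation is an Ornstein--Uhlenbeck equation on $\R^{2l}$, and it can be solved in polynomials. In the indefinite case three resonant tensors appear, and we remove them by computing the next order. This gives approximate solutions whose error is smaller than any prescribed power of $1/l$. We then show that the inverse of the linearization is bounded in H\"older norms by a \emph{fixed} power of $l$. Positive Ricci curvature is essential here, since it prevents an exponential loss in the passage from $L^2$ to $L^\infty$.

Several ingredients are borrowed. The Ornstein--Uhlenbeck limit of the spherical Laplacian is classical (\cite{Mc73}), and formal expansions of Einstein's equations in the inverse dimension are used in physics (\cite{EST13}). The use of polynomials to study the Laplacian of an isoparametric family goes back to Solomon \cite{Sol92}. We also use DeTurck's gauge \cite{De83}, F.-Y. Wang's Harnack inequality \cite{Wa97}, and the fact that Euclidean Schauder estimates do not depend on the dimension (cf. \cite{CD96}).

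Section 2 constructs the approximate solutions. Section 3 contains the estimates and the proofs of the three theorems.

\section{\textbf{Approximate Einstein metrics on $M_+$}}

From now on
$$N=2l,\qquad n=\dim M_+=N-m-2,\qquad \lambda=n-m-2,$$
and $N$ is large. Since $\delta(m)\geq2^{(m-2)/2}$, we have $m\leq2\log_2N$. All Clifford systems are treated at once, so each object below is a family of objects, one for each system. We write $a\lesssim b$ if $|a|\leq C(\log N)^Cb$ with $C$ independent of the system and of any auxiliary indices. In particular $m\lesssim1$.

For a tensor $T$, $|T|$ is the Hilbert--Schmidt norm and $|T|_{\op}$ is the supremum of $T$ on unit vectors. Integrals are taken with respect to the Riemannian measure of total mass one, and $\|\cdot\|$ is the $L^2$ norm. Unless another metric is named, all operations refer to $g_0$, and $\{e_i\}$ is an orthonormal tangent basis.

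For a metric $\gamma$ and a symmetric $2$-tensor $h$, put
\begin{gather*}
\Ro h(Y,Z)=\sum_ih(R(e_i,Y)Z,e_i),\\
\Delta_Lh=\nabla^*\nabla h-2\Ro h+\Ric\circ h+h\circ\Ric,\qquad \cE_\gamma=\Delta_L-2\lambda,
\end{gather*}
and $\xi_\gamma(h)=(\frac12d\tr h-\dv h)^\sharp$, all computed with $\gamma$. The linearization of the Ricci tensor at $\gamma$ is given by (\cite[1.174]{Be87})
\begin{equation}\label{lin}
2\Ric'(h)=\Delta_Lh-L_{\xi_\gamma(h)}\gamma,
\end{equation}
where $L$ denotes the Lie derivative.

\subsection{The induced metric}

Latin indices $a,b,c$ range over $\{*,0,\ldots,m\}$. Put $Q_*=I$ and $Q_\alpha=P_\alpha$. The vectors $\nu_a=Q_ax$ form an orthonormal basis of the normal space of $M_+$ in $\R^N$, and $\Pi=I-\sum\nu_a\otimes\nu_a$ is the tangential projection. Write $T^\top$ for the restriction to $TM_+$ of a covariant tensor on $\R^N$, and put $A_a=Q_a^\top$. The second fundamental form is $-\sum A_a\nu_a$. Hence, with $D$ the Euclidean derivative,
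\begin{equation}\label{nabla}
(\nabla_XT^\top)(Y_1,\ldots,Y_r)=(D_XT)(Y_1,\ldots,Y_r)-\sum_{a,j}A_a(X,Y_j)\,T(Y_1,\ldots,\nu_a,\ldots,Y_r),
\end{equation}
where $\nu_a$ occupies the $j$-th slot.

On $M_+$, the number $\langle P_\alpha\nu_b,\nu_c\rangle$ is $1$ if $\{b,c\}=\{*,\alpha\}$ and is $0$ otherwise. It follows that
\begin{equation}\label{traces}
\tr A_\alpha=0,\qquad\langle A_\alpha,A_\beta\rangle=(n-m)\delta_{\alpha\beta}.
\end{equation}
It also follows that $P_\alpha P_\beta x$ is a unit Killing field of $M_+$ for $\alpha\neq\beta$. We identify it with $\theta_{\alpha\beta}$. By \eqref{nabla},
\begin{equation}\label{dA}
\begin{aligned}
(\nabla_X\theta_{\alpha\beta})(Y)&=\langle P_\alpha P_\beta X,Y\rangle,\\
(\nabla_XA_\alpha)(Y,Z)&=-\sum_{\beta\neq\alpha}\big(A_\beta(X,Y)\theta_{\alpha\beta}(Z)+A_\beta(X,Z)\theta_{\alpha\beta}(Y)\big).
\end{aligned}
\end{equation}
Since $\sum A_\alpha^2=(m+1)g_0-2\Theta$, the Gauss equation gives (cf. \cite{QTY13}, \cite{TY15})
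\begin{equation}\label{gauss}
\Ro h=\sum_a\big(\langle A_a,h\rangle A_a-A_ahA_a\big),\qquad\Ric=\lambda g_0+2\Theta\leq(n-1)g_0.
\end{equation}
For a function $\varphi$ on $\R^N$, the Laplacian of its restriction to $M_+$ is
\begin{equation}\label{lap}
\Delta\varphi=\Delta_{\R^N}\varphi-\sum_aD^2\varphi(Q_ax,Q_ax)-n\,x\cdot D\varphi .
\end{equation}

Let $V_d$ be the space of restrictions to $M_+$ of polynomials of degree at most $d$, and let $H_d$ be the orthogonal complement of $V_{d-1}$ in $V_d$. Then $L^2(M_+)=\bigoplus_dH_d$.

\begin{lem}\label{spec}
The operator $-\Delta$ preserves $H_d$, and its eigenvalues there lie between $d(d+\lambda)$ and $d(d+\lambda)+(m+1)d^2$. On $H_1$ it equals $n$, and on $H_2$ it is at most $2N$.
\end{lem}

\begin{proof}
By \eqref{lap}, $\Delta$ preserves each $V_d$, and hence each $H_d$. The action of $-\Delta$ on $V_d/V_{d-1}$ is induced by the operator $d(d+\lambda)+\sum D_\alpha^2$ on homogeneous polynomials of degree $d$, where $D_\alpha=(P_\alpha x)\cdot D$. On $\Sym^d\R^N$ the operator $D_\alpha$ is self-adjoint of norm at most $d$. The last two assertions follow from \eqref{lap} and from $2\lambda+4m+8=2N$.
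\end{proof}

\subsection{Invariant tensors of low degree}

If the system is indefinite, $P_0\cdots P_m$ is a symmetric involution which commutes with $G$. In this case let $\sigma$ be the orthogonal projection onto an eigenspace of dimension at most $N/2$. In all other cases put $\sigma=0$. Define
$$\kappa=\frac{\tr\sigma}{N},\qquad f=\langle\sigma x,x\rangle-\kappa,\qquad f_\alpha=\langle\sigma P_\alpha x,x\rangle.$$
The group $G$ acts by conjugation on $W=\operatorname{Span}\{P_0,\ldots,P_m\}$, without non-zero fixed vectors.

\begin{lem}\label{inv}
Every $G$-invariant symmetric matrix lies in $\operatorname{Span}\{I,\sigma\}$. Every $G$-equivariant linear map $W\to\Sym^2\R^N$ has the form $P\mapsto BP$ with $B\in\operatorname{Span}\{I,\sigma\}$.
\end{lem}

\begin{proof}
The commutant of the system is a product of full matrix algebras over $\R$, $\mathbb{C}$ or $\mathbb{H}$, one for each isotypic component, and it is spanned by $Z$. An invariant symmetric matrix lies in its center, so it is a combination of the isotypic projections. There are two isotypic components in the indefinite case, and one otherwise (\cite{FKM81}).

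Let $P_\alpha\mapsto S_\alpha$ be equivariant. Then $S_\alpha$ commutes with $Z$ and $P_\alpha$, and anticommutes with $P_\beta$ for $\beta\neq\alpha$. So $S_\alpha P_\alpha$ is symmetric and $G$-invariant. Conjugation by $(P_\alpha+P_\beta)/\sqrt2$ shows that it does not depend on $\alpha$.
\end{proof}

From \eqref{lap} and $\sum_aQ_aP_\alpha Q_a=(2-m)P_\alpha$ we get
\begin{equation}\label{eig}
-\Delta f=2Nf,\qquad-\Delta f_\alpha=2(n+2-m)f_\alpha.
\end{equation}
With $\rho=f+\kappa$, we have $|\nabla f|^2=4(\rho-\rho^2-\sum f_\alpha^2)$ and $|\nabla f_\alpha|^2=4(\rho-\rho^2-f_\alpha^2)$. Moreover $\int(\rho-\rho^2)=\kappa-\kappa^2-\|f\|^2$. Integrating and using \eqref{eig}, we find that $\|f\|^2$ and $\|f_\alpha\|^2$ both equal $(2+o(1))\kappa(1-\kappa)/N$. Thus
\begin{equation}\label{lower}
\|f\|,\ \|f_\alpha\|\geq\frac1{2N}\qquad\text{if }\sigma\neq0.
\end{equation}

The three resonant tensors mentioned in the introduction are
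$$k_1=fg_0,\qquad k_2=\sum_\alpha f_\alpha A_\alpha,\qquad k_3=\nabla^2f.$$
They are $G$-invariant and vanish if $\sigma=0$. By \eqref{nabla},
\begin{equation}\label{sigma}
(\sigma-\kappa I)^\top=k_1+k_2+\tfrac12k_3.
\end{equation}

\subsection{Tame tensors}

Let $\cP$ be the class of covariant tensors $T$ on $\R^N$ which are invariant under the map $x\mapsto-x$, have polynomial coefficients, and satisfy $\sup_{|x|\leq1}|T|_{\op}\lesssim1$. The rank and the degree are required to be bounded independently of the system. By polarization, whose constants depend only on the degree, $D$ preserves $\cP$.

We distinguish two kinds of contraction. A \emph{link} contracts one slot of a tensor $T$ with one slot of another tensor $T'$, and its operator norm is at most $|T|_{\op}|T'|_{\op}$. A \emph{trace} contracts two slots of the same tensor $T$, and its operator norm is at most $N|T|_{\op}$. So $\cP$ is closed under tensor products, links, $N^{-1}$ times a trace, and sums of $\lesssim1$ terms.

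A tensor $T$ on $M_+$ is \emph{tame} if there are $T_0,T_1,\ldots\in\cP$ such that, for all fixed $j$ and $K$,
$$\Big|\nabla^j\Big(T-\sum_{s<K}N^{-s}T_s^\top\Big)\Big|_{\op}\lesssim N^{-K}.$$
The notation $T=O(N^{-s})$ will always mean that $N^sT$ is tame. Thus $T=T_0^\top+O(N^{-1})$ for tame $T$. If $T$ is symmetric and $G$-invariant, then by averaging we may take the $T_s$ symmetric and $G$-invariant.

By \eqref{nabla}, and since $\Pi\in\cP$, tame tensors are closed under $\nabla$ and under the operations listed above. If $\gamma=g_0+O(N^{-1})$ is a metric, the Neumann series gives $\gamma^{-1}=g_0^{-1}+O(N^{-1})$. The connection and the full curvature tensor of $\gamma$ then differ from those of $g_0$ by $O(N^{-1})$, because their formulas involve only links. Each term of $\Ric(\gamma)$, $\xi_\gamma(h)$ and $\Delta_L h$ involves a single trace, so these cost one factor $N$.

On $\Sym^2\R^N$-valued polynomials define the commuting operators
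$$\cU=x\cdot D-\frac1N\Delta_{\R^N},\qquad\p h=\frac1N\sum_a\tr(Q_ah)\,Q_a.$$
Here $\cU$ is the Ornstein--Uhlenbeck operator, acting on coefficients, and $\p$ is the orthogonal projection onto $\R I\oplus W$. Both preserve $\cP$.

\begin{lem}\label{model}
If $h\in\cP$ is a symmetric $2$-tensor and $\gamma=g_0+O(N^{-1})$, then
$$\cE_\gamma(h^\top)=N\big((\cU-2\p)h\big)^\top+O(1).$$
\end{lem}

\begin{proof}
Replacing $\gamma$ by $g_0$ changes the left side by $O(1)$. Apply \eqref{nabla} twice and take the trace. The result is the restriction of the componentwise Laplacian of $h$, plus links of tame tensors, plus terms containing $\dv A_a$. The latter is tame by \eqref{traces} and \eqref{dA}. So \eqref{lap} gives $\nabla^*\nabla h^\top=N(\cU h)^\top+O(1)$. Finally $\langle A_a,h^\top\rangle=\tr(Q_ah)+O(1)$, and the lemma follows from \eqref{gauss}.
\end{proof}

Let $\cF$ be the class of sums of $\lesssim1$ tensors $\eta\otimes\eta'$, where $\eta,\eta'$ are tame $1$-forms, uniformly over the summands. For $2$-tensors we write
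$$T\equiv T'\qquad\text{if}\qquad T-T'\in\cF+O(N^{-1}).$$

\subsection{The first correction}

Put $g_1=g_0-\frac2\lambda\Theta$.

\begin{lem}\label{first}
\begin{itemize}
\item[(i).] $N(\Ric(g_1)-\lambda g_1)\equiv c\,g_0$ for a constant $c\lesssim1$.
\item[(ii).] $\cE_{g_1}k\equiv\cE_{g_0}k$ for every tame symmetric $2$-tensor $k$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\theta$ run over the $\theta_{\alpha\beta}$ with $\alpha<\beta$, and let $FX=\nabla_X\theta$. Then $F$ is skew and $F\theta=0$. The first variation of the Levi-Civita connection in the direction $\theta\otimes\theta$ is
\begin{equation}\label{Gamma}
\Gamma^\theta(Y,Z)=\theta(Y)FZ+\theta(Z)FY.
\end{equation}

(i). Put $h=-\frac2\lambda\Theta$ and $\Gamma=-\frac2\lambda\sum\Gamma^\theta$. The difference of the connections of $g_1$ and $g_0$ is $\Xi=(I+h)^{-1}\Gamma$, and
$$\big(\Ric(g_1)-\Ric(g_0)\big)(Y,Z)=(\dv\Xi)(Y,Z)-(\nabla_Y\tau)(Z)+\tau(\Xi(Y,Z))-\tr(\Xi_Y\Xi_Z),$$
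where $\Xi_Y=\Xi(Y,\cdot)$ and $\tau(Z)=\frac12\tr((I+h)^{-1}\nabla_Zh)$. A trace against $h$ is a sum of evaluations on pairs $(\theta,\theta)$, so it costs no factor $N$. As $\tr h$ is constant and $\dv h=0$, we obtain $\tau=O(N^{-2})$ and $\dv\Xi=\dv\Gamma+O(N^{-2})$. By \eqref{Gamma},
$$\tr(\Xi_Y\Xi_Z)=\frac4{\lambda^2}\sum_{\theta,\theta'}\tr(FF')\,\theta(Y)\theta'(Z)+O(N^{-2}),$$
and the first term on the right lies in $N^{-1}\cF$. Since $\theta$ is a Killing field,
$$(\dv\Gamma^\theta)(Y,Z)=\theta(Y)\Ric(\theta,Z)+\theta(Z)\Ric(\theta,Y)-2\langle FY,FZ\rangle.$$
By \eqref{dA} and \eqref{gauss}, this equals $2\lambda\,\theta\otimes\theta-2g_0$ modulo $\cF$. Therefore, modulo $N^{-1}\cF+O(N^{-2})$,
$$\Ric(g_1)=\lambda g_0+2\Theta-4\Theta+\frac{2m(m+1)}\lambda g_0=\lambda g_1+\frac{2m(m+1)}{\lambda}g_0.$$

(ii). The Ricci endomorphisms of $g_1$ and $g_0$ are $\lambda+O(N^{-1})$ and $\lambda+2\Theta$, so the Ricci terms of the two operators agree modulo $\cF+O(N^{-1})$. In the remaining terms, everything of order at least two in $h$ is $O(N^{-1})$. Hence it suffices to show that the first variations of $\nabla^*\nabla k$ and $\Ro k$ in the direction $\theta\otimes\theta$ lie in $N\cF+O(1)$. Since $\sum\Gamma^\theta(e_i,e_i)=0$, the first of these variations is $(\nabla^2_{\theta,\theta}k)(Y,Z)+T(Y,Z)+T(Z,Y)$, where
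$$T(Y,Z)=\sum_i\Big(2(\nabla_{e_i}k)(\Gamma^\theta(e_i,Y),Z)+k\big((\nabla_{e_i}\Gamma^\theta)(e_i,Y),Z\big)\Big).$$
The second is
$$-k(R(\theta,Y)Z,\theta)+\sum_ik\big((\nabla_{e_i}\Gamma^\theta)(Y,Z)-(\nabla_Y\Gamma^\theta)(e_i,Z),\,e_i\big).$$
Substitute \eqref{Gamma}. The terms with a factor $\theta(Y)$ or $\theta(Z)$ lie in $N\cF$. The terms $(\tr F)\,k(FY,Z)$ and $\tr(kF)\langle FY,Z\rangle$ vanish, since $F$ is skew. All other terms are links of tame tensors.
\end{proof}

\begin{lem}\label{res}
$\cE_{g_1}k_i\equiv\mu_ik_i$, where $\mu_1=\mu_3=4m+8$ and $\mu_2=8$.
\end{lem}

\begin{proof}
By Lemma \ref{first} (ii) we may compute with $g_0$. By \eqref{eig}, $\Delta_Lk_1=2Nk_1$, and $2N-2\lambda=4m+8$. By the commutation formula for Hessians, $\Delta_L\nabla^2f+\nabla^2\Delta f$ is, up to sign,
$$(\nabla_Y\Ric)(Z,\nabla f)+(\nabla_Z\Ric)(Y,\nabla f)-(\nabla_{\nabla f}\Ric)(Y,Z)=4\sum_\theta\langle\Gamma^\theta(Y,Z),\nabla f\rangle.$$
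This lies in $\cF$, which settles the case of $k_3$.

For $k_2$, note that $A_aA_\alpha A_a\equiv(Q_aP_\alpha Q_a)^\top$. So \eqref{traces} and \eqref{gauss} give
$$\Ro k_2\equiv(n-m)k_2-(2-m)k_2=(n-2)k_2.$$
By \eqref{dA}, $\nabla_{\nabla f_\alpha}A_\alpha\in\cF$. Since $\dv A_\beta$ is tame, \eqref{dA} also gives
$$(\nabla^*\nabla A_\alpha)(Y,Z)\equiv\sum_{\beta\neq\alpha}\big(\langle P_\alpha P_\beta A_\beta Y,Z\rangle+\langle P_\alpha P_\beta A_\beta Z,Y\rangle\big)\equiv2m\,A_\alpha(Y,Z).$$
With \eqref{eig} we obtain $\nabla^*\nabla k_2\equiv2(n+2)k_2$. As $\Ric-\lambda g_0\in\cF$, it follows that $\cE_{g_0}k_2\equiv2(n+2)k_2-2(n-2)k_2=8k_2$.
\end{proof}

\subsection{Corrections of all orders}

From here on, an \emph{invariant tensor} is a $G$-invariant symmetric $2$-tensor on $M_+$.

\begin{lem}\label{solve}
Let $e$ be a tame invariant tensor.
\begin{itemize}
\item[(i).] If $e\equiv c\,g_0$ with a constant $c\lesssim1$, then $\cE_{g_1}v=e+O(N^{-1})$ for some invariant $v=O(N^{-1})$.
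\item[(ii).] In general, $\cE_{g_1}v=e+O(N^{-1})$ for some invariant $v=O(1)$.
\end{itemize}
\end{lem}

\begin{proof}
Write $e=E^\top+O(N^{-1})$ with $E\in\cP$ symmetric and $G$-invariant. We have $\cU=J^{-1}(x\cdot D)J$, where $J=\exp(\Delta_{\R^N}/2N)$. On polynomials of bounded degree $J^{\pm1}$ are finite sums, and they preserve $\cP$. Hence $E=\sum E_j$ with $G$-invariant $E_j\in\cP$ and $\cU E_j=jE_j$. Put
$$v_0=\frac1N\Big(\sum_{j\neq0}\frac{(1-\p)E_j}{j}+\sum_{j\neq2}\frac{\p E_j}{j-2}\Big)^{\!\top},\qquad\mathcal R(E)=(1-\p)E_0+\p E_2.$$
By Lemma \ref{model},
\begin{equation}\label{v0}
\cE_{g_1}v_0=e-\mathcal R(E)^\top+O(N^{-1}).
\end{equation}

(i). Here $E$ can be obtained by symmetrizing and averaging $cI+\sum\eta\otimes\eta'$, with $1$-forms $\eta,\eta'\in\cP$. These operations commute with $\mathcal R$, and $\mathcal R(I)=0$. Since $\tr(Q_a(\eta\otimes\eta'))$ is a link, $\p E$ lies in $N^{-1}\cP$, and so does $\p E_2$. Next, $E_0$ is the mean of $E$ for the Gaussian measure of covariance $I/N$. For a fixed unit vector $Y$, the polynomial $\eta(Y)$ is odd, and its gradient is $\lesssim(1+|x|)^d$ for a bounded $d$. By the Gaussian Poincar\'e inequality its mean square is $\lesssim N^{-1}$. So the mean of $\eta\otimes\eta'$ has operator norm $\lesssim N^{-1}$. Thus $\mathcal R(E)\in N^{-1}\cP$, and we take $v=v_0$.

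(ii). The tensor $E_0$ is constant, and the coefficients of $E_2$ have the form $\langle Bx,x\rangle-\tr B/N$. Lemma \ref{inv} and \eqref{sigma} therefore give $\mathcal R(E)^\top=\sum c_ik_i$ with constants $c_i\lesssim1$. Here we use that $|x|^2-1$ and $\langle P_\alpha x,x\rangle$ vanish on $M_+$. Put $v_1=v_0+\sum c_i\mu_i^{-1}k_i$. By \eqref{v0} and Lemma \ref{res}, $e-\cE_{g_1}v_1\equiv0$. Now apply (i) to this tensor.
\end{proof}

\begin{prop}\label{approx}
For every fixed integer $K\geq2$ there are a $G$-invariant metric $\hat g=g_1+O(N^{-2})$ and a $G$-invariant vector field $\hat\xi=O(N^{-1})$ such that
\begin{equation}\label{S}
S:=2\Ric(\hat g)-2\lambda\hat g+L_{\hat\xi}\,\hat g=O(N^{-K}).
\end{equation}
Moreover, let $\cL=\cE_{\hat g}+L_{\hat\xi}$. For every tame invariant tensor $e$ there is a tame invariant tensor $v$ with $\cL v=e+O(N^{-2})$.
\end{prop}

\begin{proof}
Put $\Phi(h)=2\Ric(g_1+h)-2\lambda(g_1+h)+L_{\xi_{g_1}(h)}(g_1+h)$. By \eqref{lin}, its derivative at $0$ is $\cE_{g_1}$. Each non-linear term costs at most one factor $N$. So for $h=O(N^{-2})$ and $v=O(N^{-s})$ with $s\geq2$,
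\begin{equation}\label{taylor}
\Phi(h+v)=\Phi(h)+\cE_{g_1}v+O(N^{-s-1}).
\end{equation}
Lemma \ref{first} (i) and Lemma \ref{solve} (i) give an invariant $h=O(N^{-2})$ with $\Phi(h)=O(N^{-2})$. Suppose that $h=O(N^{-2})$ and $\Phi(h)=O(N^{-s})$ with $s\geq2$. Lemma \ref{solve} (ii) gives an invariant $v=O(N^{-s})$ with $\cE_{g_1}v=-\Phi(h)+O(N^{-s-1})$, and then $\Phi(h+v)=O(N^{-s-1})$ by \eqref{taylor}. After finitely many steps we put $\hat g=g_1+h$ and $\hat\xi=\xi_{g_1}(h)$.

For tame $v$ we have $\cL v=\cE_{g_1}v+O(N^{-1})$. The last assertion follows by applying Lemma \ref{solve} (ii) twice.
\end{proof}

\section{\textbf{Einstein metrics on an isoparametric family}}

Fix $K$, and let $\hat g,\hat\xi,\cL$ be as in Proposition \ref{approx}. In this section $N^C$ denotes a power of $N$ whose exponent may change from line to line but \emph{does not depend on $K$}. All statements hold for $N$ above a threshold, which may depend on $K$. Note that a quantity which is $\lesssim1$ is at most $N$ above such a threshold.

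The tensor $\hat g-g_0$ is the sum of a tensor $O(N^{-1})$ of rank $\lesssim1$ and a tensor $O(N^{-2})$. So the two metrics, and also their volume forms, agree up to a relative error $\lesssim N^{-1}$. Also $\Ric(\hat g)=\lambda\hat g+O(N^{-1})$. A $4$-tensor $T$ acts on $2$-tensors, in the Hilbert--Schmidt norm, with norm at most $N|T|_{\op}$. Hence \eqref{gauss} gives, with $\hat\nabla$ the connection of $\hat g$,
\begin{equation}\label{shape}
\cL v=\hat\nabla^*\hat\nabla v+\hat\nabla_{\hat\xi}v-2\sum_a\langle A_a,v\rangle A_a+\mathcal Zv,\qquad|\mathcal Zv|\lesssim|v|,
\end{equation}
where $\mathcal Z$ has order zero. By \eqref{traces},
\begin{equation}\label{bessel}
\sum_a\langle A_a,v\rangle^2\leq N|v|^2.
\end{equation}

\subsection{The $L^2$ estimate}

\begin{prop}\label{L2}
On invariant tensors $\cL$ is invertible, and its inverse has norm at most $N^2$ in $L^2(\hat g)$.
\end{prop}

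\begin{proof}
On invariant tensors $\cL$ is Fredholm of index zero, so it suffices to bound its adjoint $\cL^*$ from below by $N^{-2}$. Suppose, for arbitrarily large $N$, that an invariant $u$ has norm $1$ in $L^2(\hat g)$ while $\cL^*u$ has norm at most $N^{-2}$.

We regard $u$ as a function $M_+\to\Sym^2\R^N$ with $u\nu_a=0$. For any function $\varphi:M_+\to\Sym^2\R^N$ put $\|\varphi\|_*^2=\|D\varphi\|^2+N\|\varphi\|^2$, where $D$ is now taken along $M_+$. From $(D_Xu)\nu_a=-uA_aX$ and \eqref{nabla} we get
\begin{equation}\label{compare}
|Du-\nabla u|\lesssim|u|,\qquad\|\varphi^\top\|_*\lesssim\|\varphi\|_*.
\end{equation}

\emph{Step 1: the equation in terms of $g_0$.} We have $|\hat\nabla\psi-\nabla\psi|\lesssim N^{-1/2}|\psi|$ for every $2$-tensor $\psi$. So for symmetric $\psi$, \eqref{shape} and \eqref{bessel} yield
\begin{equation}\label{weak}
\int\Big(\langle\nabla u,\nabla\psi\rangle-2\sum_a\langle A_a,u\rangle\langle A_a,\psi\rangle\Big)\lesssim N^{-1}\|u\|_*\|\psi\|_*.
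\end{equation}
Taking $\psi=u$ gives $\|u\|_*^2\leq4N$.

\emph{Step 2: non-tangential test functions.} Put $w_a=\sum_i(\nabla_{e_i}u)A_ae_i$. By \eqref{nabla},
$$\langle\nabla u,D\varphi\rangle=\langle\nabla u,\nabla\varphi^\top\rangle+2\sum_a\langle w_a,\varphi\nu_a\rangle.$$
We claim that $\|w_a\|\lesssim\|u\|_*$. Let $U_1,\ldots,U_N$ be the columns of $u$, which are tangent vector fields. Then $w_a$ is the tangential part of the vector with components
$$\langle A_a,\nabla U_j\rangle=\dv(A_aU_j)-(\dv A_a)(U_j).$$
Bochner's formula gives $\|\dv X\|^2\leq\|\nabla X\|^2+N\|X\|^2$ for every vector field $X$, and $|\nabla(A_aU_j)|\lesssim|\nabla U_j|+\sqrt N|U_j|$. Summing over $j$ proves the claim.

Moreover $\langle A_a,u\rangle=\tr(Q_au)$. Since $Q_a-\Pi Q_a\Pi$ has rank $\lesssim1$, we have $\langle A_a,\varphi^\top\rangle-\tr(Q_a\varphi)\lesssim|\varphi|$. So \eqref{compare} and \eqref{weak} with $\psi=\varphi^\top$ imply
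\begin{equation}\label{ambient}
\int\big(\langle Du,D\varphi\rangle-2N\langle\p u,\varphi\rangle\big)\lesssim N^{-1/2}\|u\|_*\|\varphi\|_*\lesssim\|\varphi\|_*.
\end{equation}

\emph{Step 3: $u$ is close to the resonant space.} Decompose $u$ into joint eigenfunctions of the componentwise operator $-\Delta$ and of $\p$, with eigenvalues $\mu$ and $\epsilon\in\{0,1\}$. Let $u_0$ be the sum of the components with $\epsilon=0$ and coefficients in $H_0$, and of those with $\epsilon=1$ and coefficients in $H_2$. By Lemma \ref{spec}, all other components satisfy $|\mu-2N\epsilon|\geq(\mu+N)/5$. In \eqref{ambient}, let $\varphi$ be the sum of these other components, each multiplied by the sign of $\mu-2N\epsilon$. This gives $\|u-u_0\|_*\lesssim1$, and so $\|u-u_0\|\lesssim N^{-1/2}$.

The function $u_0$ is $G$-equivariant, and $-I\in G$. By Lemma \ref{inv},
$$u_0=c_1(\sigma-\kappa I)+c_2fI+c_3\sum f_\alpha P_\alpha.$$
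If $\sigma=0$, then $u_0=0$, which is a contradiction. Otherwise the three terms are orthogonal, and \eqref{lower} gives $c_i\lesssim\sqrt N$. Thus $u_0^\top=O(N^{1/2})$.

\emph{Step 4.} By Proposition \ref{approx}, there is an invariant $v=O(N^{1/2})$ with $\cL v=u_0^\top+O(N^{-3/2})$. A tame $2$-tensor has Hilbert--Schmidt norm $\lesssim\sqrt N$, so $\|v\|\lesssim N$. Taking inner products in $L^2(\hat g)$, we obtain
$$1-o(1)=(u,u_0^\top)=(\cL^*u,v)+o(1)=o(1),$$
again a contradiction.
\end{proof}

\subsection{The H\"older estimate}

Near each point $x$, the manifold $M_+$ is a graph over the ball of radius $N^{-1}$ in $T_xM_+$. The derivatives of the graph map of any fixed order are $\lesssim1$, because $M_+$ is cut out by $\lesssim1$ quadrics whose normals $\nu_a$ are orthonormal. A $\hat g$-orthonormal basis of $T_xM_+$ thus gives a chart in which $\hat g_{ij}(0)=\delta_{ij}$, and in which the components of tame tensors and their derivatives are $\lesssim1$.

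Let $\|\cdot\|_j$ and $\|\cdot\|_{j,1/2}$ be the suprema of the $C^j$ and $C^{j,1/2}$ norms of the individual components over all these charts. A change of chart, or a contraction of a fixed number of indices, costs at most a factor $N^C$.

\begin{prop}\label{holder}
Every invariant tensor $v$ satisfies $\|v\|_{2,1/2}\leq N^C\|\cL v\|_{0,1/2}$.
\end{prop}

\begin{proof}
\emph{Step 1: the $C^0$ estimate.} In this step all operations refer to $\hat g$. By \eqref{shape} and \eqref{bessel},
$$\tfrac12\Delta|v|^2\geq|\hat\nabla v|^2-|\hat\xi||\hat\nabla v||v|-(2+o(1))N|v|^2-|\cL v||v|\geq-3N|v|^2-|\cL v|^2.$$
So $\phi=|v|^2+\sup|\cL v|^2$ satisfies $\Delta\phi\geq-6N\phi$, and hence $\phi\leq e^{6Nt}e^{t\Delta}\phi$ for $t>0$.

Wang's Harnack inequality (\cite{Wa97}, \cite[Theorem 5.6.1]{BGL14}) states that on a closed manifold with $\Ric\geq r>0$, every function $\phi\geq0$ satisfies
$$\big(e^{t\Delta}\phi(x)\big)^2\leq e^{t\Delta}(\phi^2)(y)\,\exp\frac{r\,d(x,y)^2}{e^{2rt}-1}.$$
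We take $r=N/2$ and $t=N^{-1}\log N$. By Myers' theorem $d(x,y)^2\leq2\pi^2$, so the exponential factor is at most $e^{2\pi^2}$. Integration in $y$ gives
$$(\sup\phi)^2\leq e^{2\pi^2}N^{12}\int\phi^2\leq e^{2\pi^2}N^{12}\sup\phi\int\phi.$$
Together with Proposition \ref{L2}, this yields $\|v\|_0\leq N^C\|\cL v\|_0$.

\emph{Step 2: the Euclidean estimate.} Write $[\,\cdot\,]$ for the H\"older seminorm of exponent $1/2$. For compactly supported $w\in C^{2,1/2}(\R^n)$,
\begin{equation}\label{schauder}
[\partial_i\partial_jw]\leq C_0[\Delta w]
\end{equation}
with an absolute constant $C_0$. Indeed, $\partial_i\partial_jw=-\int_0^\infty\partial_i\partial_je^{t\Delta}\Delta w\,dt$. The heat operator factors over a $3$-dimensional subspace and its complement, and the second factor does not increase $[\,\cdot\,]$. So the second and third derivatives of $e^{t\Delta}\Delta w$ along unit vectors are bounded by absolute multiples of $t^{-3/4}[\Delta w]$ and $t^{-5/4}[\Delta w]$. To compare the values at $x$ and $y$, split the integral at $t=|x-y|^2$. This proves \eqref{schauder}.

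\emph{Step 3: freezing the coefficients.} In a chart, let $\chi$ be a radial cut-off function for the ball of radius $N^{-3}$. On this ball $\sum_{i,j}|\hat g^{ij}-\delta^{ij}|\lesssim N^{-1}$. Apply \eqref{schauder} to $w=\chi v_{pq}$. The principal part of $\cL$ is the scalar operator $-\hat g^{ij}\partial_i\partial_j$, so the term $\sum\sup|\hat g^{ij}-\delta^{ij}|\,[\partial_i\partial_jw]$ can be absorbed on the left. What remains is $\chi(\cL v)_{pq}$ and at most $N^C$ terms, each bounded by $N^C\|v\|_2$. Since every point is the center of a chart,
$$\|v\|_{2,1/2}\leq N^C\big(\|\cL v\|_{0,1/2}+\|v\|_2\big).$$
Difference quotients of step $\varepsilon\leq N^{-3}$ at the centers give
$$\|v\|_2\leq N^C\big(\varepsilon^{1/2}\|v\|_{2,1/2}+\varepsilon^{-2}\|v\|_0\big).$$
Take for $\varepsilon$ a sufficiently negative fixed power of $N$, and use Step 1.
\end{proof}

\subsection{Einstein metrics on $M_+$ and $M$}

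\begin{thm}\label{main}
There are absolute constants $l_0$ and $C$ such that every focal submanifold $M_+$ of OT-FKM type with $l\geq l_0$ carries a $G$-invariant metric $g_E$ with $\Ric(g_E)=\lambda g_E$ and $|g_E-g_1|_{\op}\leq(\log l)^C/l^2$.
\end{thm}

\begin{proof}
For invariant $v$ put $X=\hat\xi+\xi_{\hat g}(v)$ and
$$\Psi(v)=2\Ric(\hat g+v)-2\lambda(\hat g+v)+L_X(\hat g+v).$$
By \eqref{lin} and \eqref{S}, $\Psi(v)=S+\cL v+\mathcal Q(v)$, where $\mathcal Q$ vanishes to second order at $0$. In a chart, each component of $\mathcal Q(v)$ is a sum of at most $N^C$ products of boundedly many factors. These factors are components of $v,\partial v,\partial^2v$ and $(\hat g+v)^{-1}$, and coefficients which are $\lesssim1$ together with their derivatives. So there is an exponent $c\geq3$, independent of $K$, such that $\|\cL^{-1}e\|_{2,1/2}\leq N^c\|e\|_{0,1/2}$ for invariant $e$, and
$$\|\mathcal Q(v)-\mathcal Q(w)\|_{0,1/2}\leq N^c\big(\|v\|_{2,1/2}+\|w\|_{2,1/2}\big)\|v-w\|_{2,1/2}$$
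on the ball of radius $N^{-c}$. Enlarging $c$, we also have on that ball
\begin{equation}\label{close}
\|(\cE_{\hat g+v}+L_X-\cL)w\|_{0,1/2}\leq N^c\|v\|_{2,1/2}\|w\|_{2,1/2}\quad\text{for all }w.
\end{equation}

Now fix $K\geq4c+2$. Then $\|S\|_{0,1/2}\leq N^{-4c-1}$ for large $N$. So the map $v\mapsto-\cL^{-1}(S+\mathcal Q(v))$ is a contraction of the ball of radius $N^{-3c}$ in the space of invariant $C^{2,1/2}$ tensors. Its fixed point solves the quasilinear elliptic system $\Psi(v)=0$, and is therefore smooth. The metric $g_E=\hat g+v$ satisfies the stated estimate, and
\begin{equation}\label{soliton}
2\Ric(g_E)+L_Xg_E=2\lambda g_E.
\end{equation}

It remains to show that $E=\Ric(g_E)-\lambda g_E=-\frac12L_Xg_E$ vanishes. Apply the linearization $\Ric'$ at $g_E$ to both sides of \eqref{soliton}. We have $\Ric'(g_E)=0$ and $\Ric'(L_Xg_E)=L_X\Ric$. By \eqref{lin} and the Bianchi identity, $2\Ric'(\Ric)=\Delta_L\Ric$. Hence $\Delta_L\Ric+L_X\Ric=0$, that is,
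$$(\cE_{g_E}+L_X)E=0.$$
As $E$ is invariant, \eqref{close} gives $\|E\|_{2,1/2}\leq N^{-c}\|E\|_{2,1/2}$. So $E=0$.
\end{proof}

\begin{thm}\label{hyp}
Apart from finitely many isoparametric families, a closed isoparametric hypersurface $M$ in a unit sphere admits an Einstein metric of positive scalar curvature if and only if $\pi_1(M)$ is finite.
\end{thm}

\begin{proof}
The condition is necessary by Myers' theorem. Assume that $\pi_1(M)$ is finite. If $g\leq2$, then $M$ is a sphere or a product of two spheres, each of dimension at least $2$, and the claim is clear. By the classification, all but finitely many of the other families are of OT-FKM type with $l\geq l_0$. For these, $M\cong M_+\times S^m$, and $m\geq2$ since $\pi_1(M)$ is finite. The product of $g_E$ with the round metric of radius $\sqrt{(m-1)/\lambda}$ is Einstein.
\end{proof}

\subsection{Isometry groups and holonomy}

\begin{thm}\label{isom}
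For $l$ sufficiently large, the following hold.
\begin{itemize}
\item[(i).] If the Clifford system is not indefinite, then $\dim\Isom(M_+,g_E)=\dim G$.
\item[(ii).] If $k=1$, then $(M_+,g_E)$ is simply connected, has holonomy $SO(n)$, and satisfies $\dim\Isom(M_+,g_E)\leq3(\log_2n)^2$.
\end{itemize}
\end{thm}

\begin{proof}
(i). By Lemma \ref{inv}, $G$ acts irreducibly on $\R^N$. So $M_+$ spans $\R^N$, $G$ acts effectively on $M_+$, and $\int x\otimes x=I/N$. The metrics $g_E$ and $g_0$, and their volume forms, agree up to a relative error $\lesssim N^{-1}$. By Lemma \ref{spec} and the min-max principle, the Laplacian of $g_E$ has exactly $N$ eigenvalues in $(0,3N/2)$. Let $\mathcal H$ be the sum of their eigenspaces, and let $u_j$ be the $L^2(g_E)$-projection of the coordinate $x_j$ to $\mathcal H$.

The function $\psi=x_j-u_j$ is odd, so it is orthogonal to the constants as well as to $\mathcal H$. Thus $\int(\langle dx_j,d\psi\rangle-nx_j\psi)$, computed with $g_E$, is at least $\|\psi\|_*^2/6$. Computed with $g_0$, it is zero. Hence $\|\psi\|_*\lesssim N^{-1}\|x_j\|_*$. For the map $u=(u_1,\ldots,u_N)$ this gives
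\begin{equation}\label{ux}
\|u-x\|\lesssim N^{-1},\qquad\|du-dx\|\lesssim N^{-1/2}.
\end{equation}

The map $u$ is $G$-equivariant, so the Gram matrix of the $u_j$ is a positive multiple of $I$. Therefore $u\circ\phi=\varrho(\phi)u$ defines a homomorphism $\varrho:\Isom(M_+,g_E)\to O(N)$ which extends the inclusion of $G$. By \eqref{ux}, $u$ is an immersion on some open set. A Killing field in the kernel of $d\varrho$ vanishes there, and hence everywhere. So $d\varrho$ is injective.

Fix an isometry $\phi$ and write $\varrho=\varrho(\phi)$. By \eqref{ux}, $\|\phi(x)-\varrho x\|\lesssim N^{-1}$, uniformly in $\phi$. Put $B=(1-\p)(\varrho^{-1}P_\alpha\varrho)$ and $q=\langle Bx,x\rangle$. Since $\varrho^{-1}P_\alpha\varrho$ is traceless, $q=\langle P_\alpha\varrho x,\varrho x\rangle$ on $M_+$. As $\phi(x)\in M_+$, it follows that $\|q\|\lesssim N^{-1}$. On the other hand,
$$|\nabla q|^2=4|Bx|^2-4\sum_a\langle Bx,Q_ax\rangle^2.$$
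Each function $\langle Bx,Q_ax\rangle$ has mean zero, so by Lemma \ref{spec} its mean square is at most $4|B|^2/(nN)$. Thus $2|B|^2/N\leq\|\nabla q\|^2\leq2N\|q\|^2$, and $|B|\lesssim1$.

Let $\p_W$ be the orthogonal projection of $\Sym^2\R^N$ onto $W$. Since $|P_\alpha|=\sqrt N$, we have shown that all conjugates of $\p_W$ by the image of $\varrho$ are within $o(1)$ of $\p_W$ in operator norm. Their Haar average $\bar\p$ commutes with this image, and has exactly $m+1$ eigenvalues greater than $1/2$. By Lemma \ref{inv}, $\bar\p$ acts on $W$ as a scalar, which is close to $1$. So $W$ is an eigenspace of $\bar\p$, and the image of $\varrho$ preserves $W$. The stabilizer of $W$ in $O(N)$ maps to $O(W)$ with kernel $Z$, so its dimension is at most $\dim G$. This proves (i).

(ii). For $k=1$ the Clifford module is irreducible, so $\dim Z\leq3$. The bound follows from (i) and $m\leq2\log_2N$. In particular $g_E$ is not symmetric.

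Here $m\geq2$, and $M_+$ is an $S^{l-m-1}$-bundle over $S^{l-1}$. So it is simply connected and has the homology of $S^{l-1}\times S^{l-m-1}$. If it were a Riemannian product, both factors would be homotopy spheres. Then $M_+$ would be homotopy equivalent to $S^{l-1}\times S^{l-m-1}$, which is false for $l>8$ by Theorem 2.3 of \cite{QTY21}. Hence $g_E$ is irreducible. It is not Ricci-flat, and it is neither K\"ahler nor quaternion-K\"ahler because $b_2=b_4=0$. By Berger's theorem (\cite[10.92]{Be87}) its holonomy group is $SO(n)$.
\end{proof}

\end{document}
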